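\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newenvironment{stmt}[1]{\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}
\newcommand{\HH}{\mathbb H}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Nb}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Per}{Per}

\title{The Sharp Diameter Bound for Closed Hyperbolic 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

A finite presentation $P=\langle a_1,\dots,a_n\mid r_1,\dots,r_m\rangle$ can be measured by its \textbf{length} or by its \textbf{triangle count},
$$\ell(P)=\sum_{i=1}^m \ell(r_i),\qquad T(P)=\sum_{i=1}^m\max\{\ell(r_i)-2,\,0\},$$
where $\ell(r_i)$ is word length. For a closed manifold $M$, let $T(M)$ be the least value of $T(P)$ over all presentations of $\pi_1(M)$. This is Delzant's invariant [D], called presentation length in [AL]. Two inequalities tie it to geometry. For the first see [C], and [DP] for this form of it.

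\begin{stmt}{Theorem 1.0 (Cooper)}
A closed hyperbolic 3-manifold satisfies $\vol(M)\le\pi\,T(M)$.
\end{stmt}

\begin{stmt}{Theorem 1.1 (White, Agol--Liu)}
There is a constant $R$ such that a closed orientable hyperbolic 3-manifold satisfies $\diam(M)\le R\,T(M)$.
\end{stmt}

White [W] stated this with $\ell(P)$ in place of $T(M)$, and introduced the method on which both [AL] and this paper build. We quote the linear bound from [AL], because Proposition 5.8 of [W] fails for $\ZZ/2^k$, which has a presentation of length $3k-1$. To our knowledge Theorem 1.1 is the best bound known. We determine the optimal coefficient, and in fact the extremal diameter up to a bounded error. Orientability is not needed.

\begin{stmt}{Theorem 5.2}
There is a constant $C$ such that every closed hyperbolic 3-manifold satisfies
$$\diam(M)+\tfrac1{200}\vol(M)\le T(M)\log 2+C .$$
\end{stmt}

Dehn fillings of slope $2^k$ attain this bound (Theorem 6.1), so that
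$$\max\{\diam(M): T(M)\le n\}=n\log2+O(1).$$
The volume term shows that manifolds within a bounded amount of the maximum have bounded volume. The constant $C$ is computable from a Margulis constant; we have not tried to make it small.

The theorem comes from an inequality that accounts for the volume and all the short geodesics at once. This inequality has a converse. Write $\lambda(\gamma)$ for the length of a primitive unoriented closed geodesic $\gamma$.

\begin{stmt}{Theorems 5.1 and 6.2}
There is a constant $\eta>0$ with the following property. Put
$$\Lambda(M)=\sum_{\lambda(\gamma)<\eta}\log_4\frac{\eta}{\lambda(\gamma)} .$$
For each $\delta>0$ there is $C_\delta$ such that every closed hyperbolic 3-manifold satisfies
$$\Lambda(M)+\tfrac3{10}\vol(M)\ \le\ T(M)\ \le\ (1+\delta)\Lambda(M)+C_\delta\vol(M).$$
\end{stmt}

Thus $T(M)$ is comparable to $\vol(M)+\Lambda(M)$, and is asymptotic to $\Lambda(M)$ when the latter dominates the volume. Delzant and Potyagailo [DP] observed that $T(M)$ is not comparable to volume, and proved that a version of $T$ taken relative to the short geodesics is. The term $\Lambda(M)$ is what has to be added to describe $T$ itself. We also obtain $\sys(M)\ge\eta\,4^{-T(M)}$, which is sharp up to the factor $\eta$. Theorem 1.1 gives such a bound with an unspecified base; compare [Sc].

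Here is the idea of the proof. Following Cooper and White, we realize a presentation by geodesic triangles in $M$. A triangle whose three sides all pass deep into one lift of a Margulis tube can at most double the meridian of that tube, so it pays for $\log2$ of radius. It has almost no area elsewhere, and so pays for almost no volume. Any other triangle pays for at most $\pi$ of volume. An isoperimetric inequality shows that, away from its ends, $M$ spends at least $5$ units of volume on each unit of diameter. Since $\pi/5<\log2$, doubling is the most efficient use of a triangle, and the margin absorbs the error terms.

Section 2 sets up the complex and localizes Cooper's inequality. Section 3 bounds the diameter by the volume and the radii of two tubes. Section 4 contains the doubling estimate. These are combined in Section 5, and Section 6 proves the converse statements.

Throughout, $M=\HH^3/G$ is closed and connected, and $\Nb_u$ denotes the closed $u$-neighborhood. The letters $c,C$ denote positive universal constants that may change from line to line.

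\section{The Straight Complex}

Cutting relators along diagonals shows that $\pi_1(M)$ has a presentation in which $T(M)$ relators have length three and the rest are shorter. We realize it geometrically, as in [C] and [W].

\begin{stmt}{Proposition 2.0 (Straight Complex)}
There are a finite 2-complex $K$, with one vertex and $T(M)$ triangular 2-cells, and a map $f:K\to M$ inducing an isomorphism on $\pi_1$, whose lift $\tilde f:\tilde K\to\HH^3$ takes each 2-cell homeomorphically onto a nondegenerate geodesic triangle. The image of the vertex can be put in any given nonempty open set.
\end{stmt}

\begin{proof}
Start from the presentation just described. Repeatedly delete any generator that is trivial in $G$, and use any relator $a^{\pm1}b^{\pm1}$ with $a\ne b$ to eliminate $b$. No relator gets longer. When these moves are exhausted, the relators of length less than three are freely trivial, since $G$ is torsion free, and we discard them. By minimality $T(M)$ relators remain. Let $K$ be the presentation complex.

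Choose $x\in\HH^3$. Send the edges to geodesic segments joining points of $Gx$, and the cell of a relator $abc$ to the triangle with vertices $x,ax,abx$. These three points are distinct. Their collinearity is a real analytic condition on $x$, so it is enough to see that it does not hold identically. If it holds for all $x$ on the axis $\alpha$ of $a$, then $ab$ preserves $\alpha$. In that case, for $x\notin\alpha$, the three points lie on the boundary of a tube about $\alpha$. This boundary is strictly convex, so they are not collinear.
\end{proof}

We identify each triangle $\Delta$ of $K$ with one of its lifts to $\HH^3$. Lengths and areas in $K$ are measured triangle by triangle and added. Each triangle has area less than $\pi$.

\begin{stmt}{Lemma 2.1 (Linking)}
Given a geodesic line $\alpha\subset\HH^3$ and $R>0$, there is an edge loop in $\tilde K$ whose image misses $\Nb_R(\alpha)$ and links $\alpha$ once.
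\end{stmt}

\begin{proof}
Given any loop in $\HH^3$, sample it at intervals of length at most one, replace each sample by a nearest vertex, and join consecutive vertices by shortest edge paths in $\tilde K$. Since $G$ acts properly and cocompactly, the result is homotopic to the given loop by a homotopy that moves points at most a distance $D$, where $D$ does not depend on the loop. Apply this to a round circle of radius $R+D+1$ about $\alpha$.
\end{proof}

\begin{stmt}{Lemma 2.2}
Let $U$ be a bounded set of finite perimeter in $\HH^3$, or in $\HH^3/\langle g\rangle$ with $g$ loxodromic. Then $2\vol(U)\le\area(\partial U)$.
\end{stmt}

\begin{proof}
Let $r$ be the distance to a geodesic line, taken to be the axis of $g$ in the second case. The vector field $\tanh(r)\,\partial_r$ is smooth and has norm less than $1$ and divergence $2$. Apply the divergence theorem.
\end{proof}

The next statement is Cooper's argument, carried out in the complement of some tubes. With $W$ empty it gives Theorem 1.0, whether or not $M$ is orientable.

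\begin{stmt}{Proposition 2.3 (Volume Outside Tubes)}
Let $W\subset M$ be a finite union of disjoint embedded tubes about closed geodesics. Then
$$\vol(M)\le\area\big(f^{-1}(M-W)\big)+\vol(W)+\tfrac12\area(\partial W).$$
\end{stmt}

\begin{proof}
Suppose that an essential loop misses $f(K)$. It lifts to a proper line that misses $\tilde f(\tilde K)$ and is properly homotopic to an axis $\alpha$ inside some $\Nb_R(\alpha)$. The loop of Lemma 2.1 links this line once. That is impossible, because the loop bounds in $\tilde K$.

Hence each of the finitely many components $U$ of $M-f(K)$ lifts isometrically to a bounded polyhedral region of $\HH^3$. Apply Lemma 2.2 to the lift of $U-W$ and sum over $U$. In the sum of the boundary areas, $f(K)-W$ is counted at most twice and $\partial W$ at most once.
\end{proof}

We say that a convex set \textbf{captures} a triangle if it meets all three sides. The intersection is then what White calls a monkey-handle.

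\begin{stmt}{Lemma 2.4 (Captured Triangle)}
Let $\Delta\subset\HH^3$ be a nondegenerate geodesic triangle captured by a closed convex set $Y$.

\noindent(i) No closed convex set disjoint from $Y$ captures $\Delta$.

\noindent(ii) For all $u\ge0$, we have $\area(\Delta-\Nb_u(Y))\le\pi e^{-u}$.
\end{stmt}

\begin{proof}
Suppose $Y'$ is as in (i) and captures $\Delta$. Some line in the plane of $\Delta$ strictly separates $Y\cap\Delta$ from $Y'\cap\Delta$. It then separates the two endpoints of each side, which is impossible for three vertices.

For (ii), choose a point of $Y$ on each side. The convex hull of these points lies in $Y$. The rest of $\Delta$ consists of at most three corner triangles, each having a vertex of $\Delta$ as apex and its base in $Y$. In polar coordinates $(t,\theta)$ about the apex, a corner has the form $t\le R(\theta)$ and has area $\int(\cosh R(\theta)-1)\,d\theta$. Its points outside $\Nb_u(Y)$ satisfy $t<R(\theta)-u$. The claim follows because $\cosh(R-u)-1\le e^{-u}(\cosh R-1)$ for $R\ge u$.
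\end{proof}

\section{Tubes and Cross Sections}

Let $G^+$ be the orientation preserving subgroup of $G$. We use the Margulis Lemma for $G^+$ in the following form [BP].

\begin{stmt}{Theorem 3.0 (Margulis)}
There is a universal $\eps\in(0,1)$ with the following property. For an axis $\alpha$ of $G$, consider the set of points moved at most $\eps$ by some nontrivial element of $G^+$ preserving $\alpha$. This set is empty or of the form $\Nb_\rho(\alpha)$, and the sets belonging to distinct axes are disjoint.
\end{stmt}

The nonempty sets project to finitely many disjoint \textbf{Margulis tubes} $V_\gamma\subset M$, with cores $\gamma$ and radii $\rho(\gamma)\ge0$. A tube of positive radius is a solid torus or a solid Klein bottle, according as its core preserves or reverses orientation. We take the vertex of $K$ to map outside all the Margulis tubes.

The \textbf{thick part} $X=M-\bigcup\operatorname{int}V_\gamma$ is connected. Since $g^2\in G^+$ for all $g\in G$, a nontrivial element of $G$ moves each point over $X$ by at least $\eps/2$. An embedded tube with radius $r$ and core length $\lambda$ has
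$$\text{volume }\pi\lambda\sinh^2r,\qquad\text{boundary area }2\pi\lambda\sinh r\cosh r,$$
and its boundary is flat, with geodesic meridians of length $2\pi\sinh r$. Put
$$\eps_0=\eps^2/128,\qquad r(\gamma)=\tfrac12\log\big(\eps_0/\lambda(\gamma)\big).$$
The following estimates are standard; compare [Me].

\begin{stmt}{Lemma 3.1 (Tube Radius)}
(i) If $\lambda(\gamma)<\eps_0$, then $\gamma$ is the core of a Margulis tube and $\rho(\gamma)\ge r(\gamma)$.

\noindent(ii) Every Margulis tube has $\rho(\gamma)\le\frac12\log(1/\lambda(\gamma))+\frac12\log(1+\vol M)+\log2$.

\noindent(iii) The sum of $1/\lambda(\gamma)$ over the orientation reversing geodesics with $\lambda(\gamma)<\eps_0$ is at most $2\vol(M)/\eps^2$.
\end{stmt}

\begin{proof}
Write $\lambda=\lambda(\gamma)$ and $\rho=\rho(\gamma)$.

(i) Let $h$ generate the stabilizer in $G^+$ of a lift of $\gamma$. It has translation length $l\le2\lambda$ and some rotation angle $\theta$. By Dirichlet's principle there is an integer $1\le n\le l^{-1/2}$ with $n\theta$ within $2\pi l^{1/2}$ of $2\pi\ZZ$. Then $h^n$ moves a point at distance $r$ from the axis by at most
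$$nl\cosh r+2\pi l^{1/2}\sinh r\le8\sqrt{2\lambda}\,e^r.$$
The right side equals $\eps$ when $r=r(\gamma)$.

(ii) We have $\lambda<1$ and $\pi\lambda\sinh^2\rho\le\vol M$. Hence $e^\rho\le1+2\sinh\rho\le2\lambda^{-1/2}\sqrt{1+\vol M}$.

(iii) Here $\gamma$ is represented by a glide reflection, whose square is a pure translation of length $2\lambda$. This square moves points over $\partial V_\gamma$ by at least $\eps$ and at most $2\lambda\cosh\rho$. So $\vol(V_\gamma)\ge\pi\lambda\big(\eps^2/(4\lambda^2)-1\big)\ge\eps^2/(2\lambda)$. Now add over the disjoint tubes.
\end{proof}

Bounding the diameter of the thick part by a chain of embedded balls, as in [W], loses a very large factor. We use an isoperimetric inequality instead. Its proof adapts the second variation argument that gives a two-sided stable minimal surface in an orientable hyperbolic 3-manifold area at least $2\pi$ (see [H]). The same computation underlies the differential inequality of Bavard and Pansu for isoperimetric profiles [BaP].

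\begin{stmt}{Proposition 3.2 (Large Cross Sections)}
Let $\Omega_0\subset M$ be a set of finite perimeter. If $\Omega_0$ and its complement both have volume at least $10$, then $\Per(\Omega_0)\ge5$.
\end{stmt}

\begin{proof}
Suppose not, and put $v_0=\vol(\Omega_0)$. By compactness and lower semicontinuity, the functional
$$E(\Omega)=\Per(\Omega)+\tfrac1{10}(\vol(\Omega)-v_0)^2$$
has a minimizer $\Omega$ among sets of finite perimeter, and $E(\Omega)<5$. Thus $\Per(\Omega)<5$ and $|\vol(\Omega)-v_0|<\sqrt{50}$, so
\begin{equation}\label{both}
\vol(\Omega)>2.9\quad\text{and}\quad\vol(M-\Omega)>2.9 .
\end{equation}
The set $\Omega$ has least perimeter for its volume. In a closed Riemannian 3-manifold, such a set is bounded by a smooth closed embedded surface $\Sigma$ of constant mean curvature [Mo]. Let $k_1,k_2$ be the principal curvatures for the outward normal, and put $H=k_1+k_2$.

No component of $\Sigma$ is a projective plane, since it would lift to an embedded projective plane in $\HH^3$. Let $\Sigma'$ be the union of the components with negative Euler characteristic, and suppose it is nonempty. Since $\Sigma$ bounds, $\chi(\Sigma)$ is even, and therefore $\chi(\Sigma')\le-2$.

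Move $\Sigma'$ outward at unit speed, leaving the other components fixed. Its area element is multiplied by $(\cosh t+k_1\sinh t)(\cosh t+k_2\sinh t)$. Let $A$ be its area and $v$ the enclosed volume. The Gauss--Bonnet theorem gives $\int(k_1k_2-1)=2\pi\chi(\Sigma')$, so at $t=0$
$$A'=HA,\qquad A''=4A+4\pi\chi(\Sigma'),\qquad v'=A,\qquad v''=HA .$$
From $E'=0$ we get $(v-v_0)/5=-H$. Then $E''\ge0$ reads
$$4A+4\pi\chi(\Sigma')+A^2/5-H^2A\ge0 .$$
Since $A<5$, this gives $8\pi\le4A+A^2/5<25$, which is false.

So every component of $\Sigma$ has $\chi\ge0$. Let $\hat M=\HH^3/G^+$, and let $\hat\Omega$ and $\hat\Sigma$ be the preimages of $\Omega$ and $\Sigma$. Each component $S$ of $\hat\Sigma$ is a sphere or a torus. As $\hat M$ is irreducible and atoroidal, $S$ bounds a solid torus or lies in a ball. In either case it bounds a compact region $R_S$ whose fundamental group has cyclic, possibly trivial, image in $G^+$. Lemma 2.2 gives $\vol(R_S)\le\frac12\area(S)$.

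Modulo $2$, the indicator function of $\hat\Omega$ and the sum of the indicator functions of the $R_S$ jump across the same surface, so they differ by a constant. Hence $\hat\Omega$ or its complement lies in $\bigcup R_S$, and has volume at most $\frac12\area(\hat\Sigma)$. Dividing by the degree of the cover, $\Omega$ or its complement has volume less than $2.5$. This contradicts \eqref{both}.
\end{proof}

\begin{stmt}{Proposition 3.3 (Diameter From Volume)}
There is a set $\mathcal S$ of at most two cores of Margulis tubes such that
$$\diam(M)\le\tfrac15\vol(M)+\sum_{\gamma\in\mathcal S}\rho(\gamma)+C .$$
\end{stmt}

\begin{proof}
Let $n$ be the least integer such that $n$ hyperbolic balls of radius $\eps/4$ have total volume at least $10$, and put $R=n\eps/2$. Suppose $p,q\in X$ and $d=d(p,q)>2R$. A path in $X$ from $p$ to $q$ contains points at distances $0,\eps/2,\dots,(n-1)\eps/2$ from $p$. The balls of radius $\eps/4$ about them are embedded, disjoint and contained in $B(p,R)$. So $\vol B(p,R)\ge10$, and likewise $\vol B(q,R)\ge10$. Proposition 3.2 then applies to $B(p,t)$ for almost every $t\in(R,d-R)$, and the coarea formula gives $\vol(M)\ge5(d-2R)$. Thus any two points of $X$ are at distance at most $D=\frac15\vol(M)+2R$.

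Now let $x,y$ realize the diameter. A point of $V_\gamma$ is within $\rho(\gamma)$ of $X$, which proves the claim unless $x$ and $y$ lie in the same tube $V_\gamma$. In that case let $u,v$ be their distances from the core. Travelling through the core, or through $X$, gives
$$d(x,y)\le u+v+\lambda(\gamma),\qquad d(x,y)\le2\rho(\gamma)-u-v+D .$$
The average of these bounds is at most $\rho(\gamma)+D+1$.
\end{proof}

\section{Bounds On Relative Cycles}

Both [W] and [AL] control a tube by estimating determinants in the homology of the part of $K$ that maps into it. We need an estimate that loses exactly a factor of two for each captured triangle, and nothing for the other triangles. Hadamard's inequality is too weak for this, so we count matchings. The count is a variant of Foregger's bound for the permanent of a fully indecomposable matrix [F].

\begin{stmt}{Lemma 4.0 (Small Kernel Vectors)}
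Let $B$ be an integer matrix in which every column has $\ell^1$-norm at most $3$, and at most $t$ columns have $\ell^1$-norm $3$. Then the kernel of $B$ is spanned over $\mathbb Q$ by integer vectors whose entries have absolute value at most $2^{t+2}$.
\end{stmt}

\begin{proof}
The kernel is spanned by its nonzero vectors of minimal support. Let $z$ be one of them, with support of size $n$. If $n=1$, then $z$ is a multiple of a coordinate vector. Otherwise keep only the $n$ columns in the support. By minimality they have rank $n-1$, so we can choose $n-1$ rows forming a matrix $B'$ with kernel $\mathbb Qz$. By Cramer's rule, $z$ is proportional to the vector $(\pm\det B'_j)_j$, where $B'_j$ is $B'$ with column $j$ deleted.

Form the bipartite multigraph on the rows and columns of $B'$ that has $|B'_{ij}|$ edges between row $i$ and column $j$. It is connected. Indeed, no row is zero, and restricting $z$ to the columns in one component gives a vector in $\ker B'$, so that component contains all the columns. The graph has $2n-1$ vertices and at most $2n+t$ edges. Its cycle space over $\ZZ/2$ therefore has dimension at most
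$$(2n+t)-(2n-1)+1=t+2.$$

Expanding the determinant shows that $|\det B'_j|$ is at most the number of matchings that cover every vertex except column $j$. Regarded as 1-chains modulo $2$, these matchings all have the same boundary. So there are at most $2^{t+2}$ of them.
\end{proof}

\begin{stmt}{Proposition 4.1 (Doubling Bound)}
Let $\gamma$ be the orientation preserving core of a Margulis tube, and let $V$ be the tube of radius $r$ about $\gamma$, where $0<r\le\rho(\gamma)$. Assume that $\partial V$ is transverse to the edges and triangles of $K$. Let $L$ be the length of $f^{-1}(\partial V)$, and let $t$ be the number of triangles of $K$ that are captured by some lift of $V$. Then
$$r\le t\log2+\log(1+2L).$$
\end{stmt}

\begin{proof}
Call the components of the intersections of $f^{-1}(V)$ with the edges of $K$ \textbf{segments}. Call the nonempty intersections of a triangle of $K$ with the individual lifts of $V$ \textbf{pieces}. There are finitely many of each, and we orient them. Since lifts of $V$ are convex and contain no vertex, a piece is a disc whose boundary consists of at most three segments together with curves mapping to $\partial V$. By Lemma 2.4(i), exactly $t$ pieces have three segments in their boundary. So the relative boundary map
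$$B:\ZZ^{\{\text{pieces}\}}\longrightarrow\ZZ^{\{\text{segments}\}}$$
satisfies the hypothesis of Lemma 4.0.

If $z\in\ker B$, the segments cancel in $\partial z$. Then $f(\partial z)$ is a 1-cycle on the torus $\partial V$, of length at most $L\max|z_j|$, and it bounds in $V$. It is therefore homologous in $\partial V$ to $\phi(z)$ times the meridian, for a homomorphism $\phi:\ker B\to\ZZ$.

We claim that $\phi\ne0$. Fix a lift $\tilde V$. By Lemma 2.1 there is an edge loop in $\tilde K$ whose image misses $\tilde V$ and links it once. This loop bounds a finite cellular 2-chain $w$. Replace each triangle of $w$ by its part mapping into $\tilde V$, and call the resulting chain $\tilde z$. Because $\partial w$ misses $\tilde V$, the segments cancel in $\partial\tilde z$, so $\tilde z$ projects to some $z\in\ker B$. The chain $w-\tilde z$ gives a homology from the loop to $\tilde f(\partial\tilde z)$ in the complement of the interior of $\tilde V$. Thus $\tilde f(\partial\tilde z)$ is homologous to a meridian of the cylinder $\partial\tilde V$, and $\phi(z)=\pm1$.

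By Lemma 4.0 there is now a vector $z\in\ker B$ with $\phi(z)\ne0$ and $\max|z_j|\le2^{t+2}$. A cycle on the flat torus $\partial V$ that represents a nonzero multiple of the meridian has length at least $2\pi\sinh r$. Hence $2\pi\sinh r\le2^{t+2}L$, and
\[e^r\le1+2\sinh r\le2^t(1+2L).\qedhere\]
\end{proof}

\section{Proof Of The Main Inequalities}

Proposition 2.3 charges volume to area outside the tubes, and Proposition 4.1 charges radius to captured triangles. A triangle captured near the boundary of a tube could be charged twice. We now shrink the tubes to a depth at which this happens very little.

\begin{stmt}{Proposition 5.0}
There is a constant $C_1$ such that for any $k\ge0$ distinct orientation preserving geodesics $\gamma_1,\dots,\gamma_k$ of length less than $\eps_0$,
$$0.31\vol(M)+\sum_{i=1}^k\log_4\frac{\eps_0}{\lambda(\gamma_i)}\le T(M)+C_1k .$$
\end{stmt}

\begin{proof}
For $k=0$ this follows from Proposition 2.3 with $W$ empty, so let $k\ge1$. Write $T=T(M)$, $r_i=r(\gamma_i)$ and $\kappa=1/100$. For $s\ge0$, let $W(s)$ be the union of the closed tubes of radius $r_i-s$ about those $\gamma_i$ with $r_i\ge s$. By Lemma 3.1(i) they lie in distinct Margulis tubes. For each of them, both the volume and half the boundary area are at most $\pi\lambda(\gamma_i)e^{2r_i}/4=\pi\eps_0/4$.

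For a triangle $\Delta$ of $K$, let $s_\Delta$ be the largest $s$ such that $\Delta$ is captured by a lift of a component of $W(s)$. Put $s_\Delta=0$ if there is no such $s$. Define
$$F(s)=\sum_\Delta\min\{1,e^{s-s_\Delta}\}.$$
If $s<s_\Delta$, the $(s_\Delta-s)$-neighborhood of the capturing lift is a lift of a component of $W(s)$. So Lemma 2.4(ii) gives
\begin{equation}\label{out}
\area\big(f^{-1}(M-W(s))\big)\le\pi F(s)\qquad\text{for all }s\ge0 .
\end{equation}

\emph{Choice of depth.} The function $F$ is continuous, positive and bounded. Let $\sigma\ge0$ maximize $e^{-\kappa s}(F(s)+k)$, and put $F_0=F(\sigma)$. Comparison with $s=0$ gives
\begin{equation}\label{depth}
\sigma\le\kappa^{-1}\log(1+F_0/k).
\end{equation}
The right derivative of $F$ at $\sigma$ is $F'_+=\sum_{s_\Delta>\sigma}e^{\sigma-s_\Delta}$, and maximality gives $F'_+\le\kappa(F_0+k)$. Since $F_0=\#\{\Delta:s_\Delta\le\sigma\}+F'_+$, we obtain
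\begin{equation}\label{count}
\#\{\Delta:s_\Delta>\sigma\}\le T-(1-\kappa)F_0+\kappa k .
\end{equation}

\emph{Volume.} Proposition 2.3 for $W(\sigma)$, together with \eqref{out}, gives
\begin{equation}\label{volume}
\vol(M)\le\pi F_0+k .
\end{equation}

\emph{Radii.} Distance to a core is 1-Lipschitz. By the coarea formula and \eqref{out},
$$\int_\sigma^{\sigma+1}\operatorname{length}f^{-1}(\partial W(s))\,ds\le\pi F(\sigma+1)\le\pi eF_0<9F_0 .$$
By Sard's theorem we may choose $s\in(\sigma,\sigma+1)$, different from every $r_i$, such that this length is at most $9F_0$ and $\partial W(s)$ is transverse to the edges and triangles of $K$. If $r_i>s$, let $L_i$ and $t_i$ be the quantities of Proposition 4.1 for the $i$th tube of $W(s)$. Otherwise put $L_i=t_i=0$. In both cases
$$r_i\le s+t_i\log2+\log(1+2L_i).$$
We have $\sum L_i\le9F_0$. By Lemma 2.4(i) no triangle is counted for two different tubes, so $\sum t_i$ is bounded by \eqref{count}. Summing over $i$, and using \eqref{depth} and the concavity of the logarithm, we get
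$$\sum_ir_i\le\big(T-(1-\kappa)F_0+\kappa k\big)\log2+k+k(\kappa^{-1}+1)\log(1+18F_0/k).$$
There is a constant $C$ with $(\kappa^{-1}+1)\log(1+18x)\le\kappa x\log2+C$ for all $x\ge0$. Taking $x=F_0/k$ and dividing by $\log2$, we find
$$\sum_i\log_4\frac{\eps_0}{\lambda(\gamma_i)}=\sum_i\frac{r_i}{\log2}\le T-0.98\,F_0+Ck .$$
Since $0.98/\pi>0.31$, the proposition follows from \eqref{volume}.
\end{proof}

We now fix the constant $\eta$ in the definition of $\Lambda(M)$ to be
$$\eta=\eps_0\min\{4^{-C_1},e^{-4}\}.$$

\begin{stmt}{Theorem 5.1}
Every closed hyperbolic 3-manifold satisfies $\Lambda(M)+\frac3{10}\vol(M)\le T(M)$.
\end{stmt}

\begin{proof}
Apply Proposition 5.0 to all the orientation preserving geodesics shorter than $\eta$. By the choice of $\eta$, their contribution to $\Lambda(M)$ is at most $T(M)-0.31\vol(M)$. By Lemma 3.1(iii) and the inequality $\log_4x\le x$, the orientation reversing geodesics contribute at most $2\eta\vol(M)/\eps^2\le0.01\vol(M)$.
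\end{proof}

\begin{stmt}{Theorem 5.2}
There is a constant $C$ such that every closed hyperbolic 3-manifold satisfies
$$\diam(M)+\tfrac1{200}\vol(M)\le T(M)\log 2+C .$$
\end{stmt}

\begin{proof}
Let $\mathcal S$ be given by Proposition 3.3. It has at most two elements, so
$$\sum_{\gamma\in\mathcal S}\tfrac12\log\frac1{\lambda(\gamma)}\le\Lambda(M)\log2+\log\frac1\eta .$$
Lemma 3.1(ii) and Theorem 5.1 now give
\begin{align*}
\diam(M)&\le\tfrac15\vol(M)+\log(1+\vol M)+\Lambda(M)\log2+C\\
&\le T(M)\log2-\big(\tfrac3{10}\log2-\tfrac15\big)\vol(M)+\log(1+\vol M)+C .
\end{align*}
Finally $\frac3{10}\log2-\frac15>0.007$, and $\log(1+x)\le0.002\,x+C$ for all $x\ge0$.
\end{proof}

\begin{stmt}{Corollary 5.3}
(i) For every presentation $P$ of $\pi_1(M)$ we have $\diam(M)\le\ell(P)\log2+C$. If all relators have length at most three, then $\diam(M)\le\frac13\ell(P)\log2+C$.

\noindent(ii) The product of the lengths of any $k$ distinct primitive closed geodesics is at least $\eta^k4^{-T(M)}$. In particular, $\sys(M)\ge\eta\,4^{-T(M)}$.
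\end{stmt}

\begin{proof}
For (i), note that $T(P)\le\ell(P)$ in general, and $T(P)\le\ell(P)/3$ in the second case. Part (ii) follows from $\Lambda(M)\le T(M)$.
\end{proof}

\section{Sharpness}

By the \textbf{cost} of a list of relators we mean its contribution to $T(P)$. To impose a Dehn filling relation cheaply, we use the addition chains of Brauer [Br] and Straus [St].

\begin{stmt}{Lemma 6.0 (Addition Chain)}
Let $x,y$ be generators in a presentation that commute in the group presented. Let $w\ge1$ and $(p,q)\ne(0,0)$ be integers. One can present the quotient by $x^py^q$ by adding generators and relators at a cost of at most
$$4^w+(1+1/w)\log_2\max\{|p|,|q|\}.$$
\end{stmt}

\begin{proof}
Inverting $x$ or $y$ if necessary, assume $p,q\ge0$. Introduce a generator for each $x^iy^j$ with $0\le i,j<2^w$, at cost at most one each. Write $p$ and $q$ in base $2^w$, with digits $p_0,\dots,p_n$ and $q_0,\dots,q_n$, where $nw\le\log_2\max\{p,q\}$. Put $z_n=x^{p_n}y^{q_n}$ and $z_j=z_{j+1}^{2^w}x^{p_j}y^{q_j}$. Each step consists of $w$ squarings and one multiplication, and so costs $w+1$. Then $z_0=x^py^q$, and the relator $z_0$ costs nothing.
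\end{proof}

Fix an orientable hyperbolic 3-manifold $N$ of finite volume with one cusp, and a basis $x,y$ of the cusp group. Let $N(p,q)$ be the Dehn filling that kills $x^py^q$, and put $m=\max\{|p|,|q|\}$. For large $m$ it is hyperbolic, and the core of the filling is a geodesic [Th]. By Neumann and Zagier [NZ], this geodesic has length $2\pi/Q(p,q)+O(m^{-4})$, where $Q$ is a positive definite quadratic form. In the next theorem the implied constants depend only on $N,x,y$.

\begin{stmt}{Theorem 6.1}
(i) The manifolds $M_k=N(2^k,1)$ satisfy
$$T(M_k)=k+O(1),\qquad\diam(M_k)=k\log2+O(1),\qquad\sys(M_k)=4^{-k+O(1)} .$$
(ii) As $m\to\infty$, we have $T(N(p,q))\sim\log_2m$ and $\diam(N(p,q))\sim\log m$.
\end{stmt}

\begin{proof}
The core $\gamma$ has length comparable to $m^{-2}$. By Lemma 3.1(i) and Theorem 5.2,
$$\log m-O(1)\le\rho(\gamma)\le\diam N(p,q)\le T(N(p,q))\log2+C .$$
So it remains to bound $T$ from above. Fix a presentation of $\pi_1(N)$, with relators of length at most three, that has $x$ and $y$ among its generators. For (i), put $x_0=x$ and add generators $x_1,\dots,x_k$ with relators $x_{j-1}^2x_j^{-1}$ and $x_ky$. This costs $k$. The estimate for the systole then follows from the length of $\gamma$ and Corollary 5.3(ii). For (ii), apply Lemma 6.0 with $w$ arbitrarily large.
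\end{proof}

Taking $k=n-O(1)$ shows that the largest diameter among manifolds with $T(M)\le n$ is $n\log2+O(1)$. The same presentations show that the coefficient $\frac13\log2$ in Corollary 5.3(i) is optimal.

We finish with the converse to Theorem 5.1. The thick part is presented by the usual nerve construction, as in [G] and [DP], and the meridians are then killed using Lemma 6.0.

\begin{stmt}{Theorem 6.2}
For each $\delta>0$ there is $C_\delta$ such that every closed hyperbolic 3-manifold satisfies $T(M)\le(1+\delta)\Lambda(M)+C_\delta\vol(M)$.
\end{stmt}

\begin{proof}
If $\lambda(\gamma)<\eta$, then $\rho(\gamma)\ge2$ by Lemma 3.1(i). For such $\gamma$, let $U_\gamma$ be the open tube of radius $\rho(\gamma)-1$, and put $X'=M-\bigcup U_\gamma$. The lifts of these tubes are convex and at mutual distance at least $2$. By van Kampen's theorem, $\pi_1(M)$ is the quotient of $\pi_1(X')$ by the meridians of the $U_\gamma$.

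\emph{Local geometry.} There is a universal $b\in(0,1)$ such that each nontrivial $g\in G$ moves each point $z$ over $X'$ by at least $20b$. Over $X$, and over a Margulis tube whose core has length at least $\eta$, the displacement is at least $\eta/2$. Any other $z$ is within distance $1$ of a point $z'$ over $X$. If $g$ moves $z$ by $d$, the points $g^jz'$ with $0\le j\le1/d$ are $\eps/2$-separated and lie in $B(z,2)$. Hence $1/d\le C$, as required.

At most one lift of a tube $U_\gamma$ comes within distance $b$ of $z$, and it lies on one side of a plane through $z$. So, in the path metric of $X'$, every ball of radius $b/2$ contains a hyperbolic half ball of that radius.

\emph{The nerve.} Choose a maximal $b$-separated set in the path metric of $X'$, and cover $X'$ by the open balls of radius $2b$ about its points. By volume comparison, there are at most $C\vol(M)$ balls and each meets at most $C$ others. The nerve $Y$ of the cover therefore has at most $C\vol(M)$ triangles. Collapsing a maximal tree gives a presentation of $\pi_1(Y)$ of cost at most $C\vol(M)$.

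A partition of unity gives a map $\nu:X'\to Y$. It is onto on $\pi_1$, because the balls are path connected. It sends a loop of length $l$ to the class of an edge loop of length at most $l/b+1$. Let $h:Y\to M$ send each simplex to the small straight simplex on the corresponding centers. This is well defined by the choice of $b$, and $h\nu$ is homotopic to the inclusion along short geodesics. It follows that $\pi_1(M)$ is the quotient of $\pi_1(Y)$ by the images of the meridians.

\emph{The meridians.} Fix $\gamma$, and write $\lambda=\lambda(\gamma)$, $r=\rho(\gamma)-1$ and $v=v_\gamma=\vol(U_\gamma)$. Lemma 3.1(i) gives $v\ge c$. The surface $\partial U_\gamma$ has area $2v\coth r\le3v$, and its meridian has length $\mu=2\pi\sinh r=\sqrt{4\pi v/\lambda}$.

If $\gamma$ reverses orientation, the square of its glide reflection shows that $2\lambda\cosh r\ge20b$. Hence $\mu=\area(\partial U_\gamma)/(\lambda\cosh r)\le Cv$, and we add the meridian as a relator at cost at most $Cv$.

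Otherwise $\partial U_\gamma$ is a flat torus with systole at least $\min\{20b,2\pi\sinh1\}$. A reduced basis $x,y$ of its lattice makes an angle between $\pi/3$ and $2\pi/3$. So $x$ and $y$ have length at most $Cv$, and the meridian is $x^py^q$ with $|p|,|q|\le C\mu$. Therefore
$$\log_2\max\{|p|,|q|\}\le\log_4(\eta/\lambda)+Cv .$$
Introduce generators for the images of $x$ and $y$, at cost at most $Cv$. They commute, so Lemma 6.0 applies, and we take $w=\lceil1/\delta\rceil$. Since $v\ge c$, killing the meridian costs at most $(1+\delta)\log_4(\eta/\lambda)+C_\delta v$ in all.

The theorem follows on summing over $\gamma$, because $\sum v_\gamma\le\vol(M)$.
\end{proof}

\noindent\textbf{Remark.} We have found the optimal coefficient for $T(M)$, and for $\ell(P)$ when the relators have length at most three. We have not found it for $\ell(P)$ with relators of unrestricted length. Corollary 5.3 shows that it is at most $\log2$. Using fourth powers in place of squares in the proof of Theorem 6.1(i) shows that it is at least $\frac25\log2$.

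\section*{References}

\noindent[AL] Agol, I. and Liu, Y., \emph{Presentation length and Simon's conjecture}, J. Amer. Math. Soc. \textbf{25} (2012), 151--187.
\smallskip

\noindent[BaP] Bavard, C. and Pansu, P., \emph{Sur le volume minimal de $\mathbb R^2$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986), 479--490.
\smallskip

\noindent[BP] Benedetti, R. and Petronio, C., \emph{Lectures on Hyperbolic Geometry}, Springer (1992).
\smallskip

\noindent[Br] Brauer, A., \emph{On addition chains}, Bull. Amer. Math. Soc. \textbf{45} (1939), 736--739.
\smallskip

\noindent[C] Cooper, D., \emph{The volume of a closed hyperbolic 3-manifold is bounded by $\pi$ times the length of any presentation of its fundamental group}, Proc. Amer. Math. Soc. \textbf{127} (1999), 941--942.
\smallskip

\noindent[D] Delzant, T., \emph{D\'ecomposition d'un groupe en produit libre ou somme amalgam\'ee}, J. Reine Angew. Math. \textbf{470} (1996), 153--180.
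\smallskip

\noindent[DP] Delzant, T. and Potyagailo, L., \emph{On the complexity and volume of hyperbolic 3-manifolds}, arXiv:0811.4274.
\smallskip

\noindent[F] Foregger, T. H., \emph{An upper bound for the permanent of a fully indecomposable matrix}, Proc. Amer. Math. Soc. \textbf{49} (1975), 319--324.
\smallskip

\noindent[G] Gelander, T., \emph{Homotopy type and volume of locally symmetric manifolds}, Duke Math. J. \textbf{124} (2004), 459--515.
\smallskip

\noindent[H] Hass, J., \emph{Acylindrical surfaces in 3-manifolds}, Michigan Math. J. \textbf{42} (1995), 357--365.
\smallskip

\noindent[Me] Meyerhoff, R., \emph{A lower bound for the volume of hyperbolic 3-manifolds}, Canad. J. Math. \textbf{39} (1987), 1038--1056.
\smallskip

\noindent[Mo] Morgan, F., \emph{Regularity of isoperimetric hypersurfaces in Riemannian manifolds}, Trans. Amer. Math. Soc. \textbf{355} (2003), 5041--5052.
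\smallskip

\noindent[NZ] Neumann, W. D. and Zagier, D., \emph{Volumes of hyperbolic three-manifolds}, Topology \textbf{24} (1985), 307--332.
\smallskip

\noindent[Sc] Scull, J., \emph{Systole length in hyperbolic $n$-manifolds}, arXiv:2102.00825.
\smallskip

\noindent[St] Straus, E. G., \emph{Addition chains of vectors (Problem 5125)}, Amer. Math. Monthly \textbf{71} (1964), 806--808.
\smallskip

\noindent[Th] Thurston, W. P., \emph{The Geometry and Topology of Three-Manifolds}, Princeton lecture notes (1979).
\smallskip

\noindent[W] White, M. E., \emph{A diameter bound for closed, hyperbolic 3-manifolds}, arXiv:math/0104192.

\end{document}
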